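\documentclass[12pt,english]{smfart}

\usepackage{smfthm}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Fpbar}{\overline{\mathbf{F}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ts}{\widetilde{\sigma}}
\newcommand{\tO}{\widetilde{\Omega}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\bo}{\overline{o}}
\newcommand{\bu}{\overline{u}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\GL}{\operatorname{GL}}
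\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\smat}[1]{\left( \begin{smallmatrix} #1 \end{smallmatrix} \right)}


\title[Irreducible Banach representations of maximal dimension]
{Irreducible Banach representations of $\GL_2(\Qp)$ of maximal Gelfand-Kirillov dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $p \geq 7$, we construct absolutely irreducible admissible $p$-adic Banach representations of $\PGL_2(\Qp)$ of Gelfand-Kirillov dimension $3$. They depend on infinitely many independent parameters, and their norms can be made to grow arbitrarily slowly.
\end{abstract}

\maketitle

\setlength{\baselineskip}{18pt}

\section*{Introduction}

Let $L$ be a finite extension of $\Qp$, with ring of integers $\OO$ and uniformizer $\varpi$, and let $\Pi$ be a continuous representation of $\GL_2(\Qp)$ on an $L$-Banach space. It is called admissible if its dual is finitely generated over $L \otimes_{\OO} \OO[\![\GL_2(\Zp)]\!]$ (see \cite{ST}), unitary if it has an invariant norm defining its topology, and irreducible if it is topologically irreducible.

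Over $\Fpbar$, the smooth irreducible representations of $\GL_2(\Qp)$ are known without any side condition: Barthel-Livn\'e \cite{BL} and Breuil \cite{Br} listed those that have a central character, and Berger \cite{Be} showed that there are no others. The classification of the absolutely irreducible admissible Banach representations by the $p$-adic Langlands correspondence \cite{Co,P13,CDP} came with two side conditions, a central character and unitarity. Dospinescu and Schraen \cite{DS} removed the first one. Dropping the second one lets in the non-unitary principal series, and the tensor products of irreducible unitary representations with finite-dimensional ones. All of these have Gelfand-Kirillov dimension at most $1$, and one may ask whether their constituents exhaust the list. We show that this is very far from being the case. Let $G = \PGL_2(\Qp)$ and $K=\PGL_2(\Zp)$.

\begin{enonce*}{Theorem A}
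Assume that $p \geq 7$ and that $L$ has residue field $\Fp$. There is an absolutely irreducible admissible $L$-Banach representation $\Pi$ of $G$ whose restriction to $K$ is a direct summand of $C^0(K,L)^n$ for some $n$. It has a $K$-invariant norm for which the operator $\smat{p&0\\0&1}$ has norm at most $|\varpi|^{-1}$.
\end{enonce*}

The dual of $\Pi$ is thus a nonzero projective module over the Iwasawa algebra, so that $\Pi$ has the largest possible Gelfand-Kirillov dimension, namely $3$. The case $L=\Qp$ gives examples over every $L$ by extension of scalars. When $L$ is very ramified, $|\varpi|^{-1}$ is as close to $1$ as we like. Pa\v{s}k\={u}nas' finiteness theorem for unitary representations (theorem 1.1 of \cite{P13}) therefore fails as soon as one allows the norm to grow at some exponential rate, however small.

The absolutely irreducible unitary representations of $G$ move in families of dimension at most $3$. Ours do not fit in families of bounded dimension. For an even integer $k \geq 0$, let $V_k = \Sym^k L^2 \otimes \det^{-k/2}$, and let $c_k(\Pi)$ be the trace of the spherical Hecke operator on the finite-dimensional space $\Hom_K(V_k,\Pi)$.

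\begin{enonce*}{Theorem B}
Let $k_1,\hdots,k_d$ be distinct nonnegative multiples of $2(p+1)$. As $\Pi$ runs through the representations that have the properties listed in theorem A, the points $(c_{k_1}(\Pi),\hdots,c_{k_d}(\Pi))$ cover a nonempty open subset of $L^d$.
\end{enonce*}

The representations that we construct contain locally algebraic vectors of all the weights $k \in 2(p+1)\mathbf{Z}_{\geq 0}$. In particular, their locally analytic vectors have infinite length and no infinitesimal character, contrary to the conjecture in the introduction of \cite{DS}. The lack of an infinitesimal character is unavoidable, since having one forces the dimension to be at most $1$ (see \cite{DPS,So}). We say nothing about $p \leq 5$, nor about irreducible representations of dimension $2$.

Unexpectedly large irreducible representations in characteristic $p$ have been found for other groups by Le \cite{Le}, Ghate-Le-Sheth \cite{GLS}, Le-Singh \cite{LS} and Huang \cite{Hua}. No such example exists for $\GL_2(\Qp)$, so ours cannot come from lifting one. We obtain the action of $G$ by gluing actions of two compact subgroups on an injective object, as in \cite{BP} and \cite{P10b}; the representations built there are smooth or unitary. The arguments of \S\ref{pos} are inspired by the use of half-trees in Colmez' functor \cite{Co} and in Hu's canonical diagrams \cite{Hu}. A distant model for theorem A is Stafford's construction of simple non-holonomic modules \cite{St}.

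Here is an outline of the proof. The group $G$ is generated by $K$ and $s=\smat{0&1\\p&0}$. We start with a $K$-stable lattice, and let $s$ act with the three slopes $-1$, $0$ and $1$. Modulo $\varpi$, the operator $\varpi s$ gives the action of $s$ on a large supersingular representation $\Omega$, and the part of slope $0$ gives an involution $\tau$ that we are free to choose. A closed subrepresentation of $\Pi$ determines a subrepresentation $C$ of $\Omega$ and a $\tau$-stable space $M'$. If $\tau$ is generic and $C \neq \Omega$, then $M'$ has to be finite. We rule this out by comparing the nilpotence orders of the upper and lower unipotent subgroups: they are equal on a representation that has an action of $s$, and in the ratio $p:1$ on a representation of $K$. Hence $C=\Omega$, and irreducibility follows.

\section{Breuil and Pa\v{s}k\={u}nas' supersingular representations}
\label{bp}

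We assume throughout that $p \geq 7$. Let $P \subset G$ be the upper triangular subgroup, $I \subset K$ the upper triangular Iwahori subgroup, and $I_1$ its pro-$p$ Sylow subgroup. Let
\[ w = \smat{0&1\\1&0}, \quad t = ws = \smat{p&0\\0&1}, \quad u = \smat{1&1\\0&1}, \quad \bu = sus = wu^pw, \]
and let $N = I \cup sI$. The group $G$ is the amalgam of $K$ and $N$ over $I$ (see \cite{Se}). The elements $k_\infty = 1$ and $k_x = u^x w$, for $x \in \{0,\hdots,p-1\} = \Fp$, represent $K/I$. Let $\alpha : I \to \Fp^\times$ be the character $\smat{a&b\\c&d} \mapsto a/d$.

A \emph{module} over a compact open subgroup of $G$ means an admissible smooth $\Fp$-linear representation of that subgroup. Modules are artinian, and their subquotients are modules. A map $f$ between representations of $I$ is \emph{semilinear} if $f(iv) = (sis)f(v)$ for $i \in I$.

Let $\sigma = \Sym^2 \Fp^2 \otimes \det^{-1}$ and $\ts = \Sym^{p-3} \Fp^2 \otimes \det$. The group $I$ acts on the lines $\sigma^{I_1}$ and $\ts^{I_1}$ by $\alpha$ and $\alpha^{-1}$. Let $T$ be the Hecke operator of \cite{BL}, and let
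\[ \pi = (\ind_K^G \sigma)/T \simeq (\ind_K^G \ts)/T. \]
By \cite{Br}, $\pi$ is admissible and absolutely irreducible, its $K$-socle is $\sigma \oplus \ts$, and $\pi^{I_1}$ is the sum of the lines $\sigma^{I_1}$ and $\ts^{I_1}$, which are exchanged by $s$. Let $\BB$ be the category of smooth $\Fp$-linear representations of $G$ that are unions of representations of finite length with all constituents isomorphic to $\pi$. We use the following results of Pa\v{s}k\={u}nas.

\begin{theo}\label{pas}
Let $\tO$ be an injective envelope of $\pi$ in $\BB$.
\begin{enumerate}
\item $\tO$ is injective in the category of all smooth $\Fp$-linear representations of $G$. The ring $\tR = \End_G(\tO)$ is a power series ring in $3$ variables over $\Fp$, and $\Hom_G(-,\tO)$ is an anti-equivalence between $\BB$ and the category of compact $\tR$-modules.
\item Every $P$-stable subspace of an object of $\BB$ is $G$-stable.
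\item There is an $I$-submodule $\pi^+ \subset \pi$, having finitely many $u$-fixed vectors, such that $\pi = \pi^+ + s\pi^+$.
\end{enumerate}
\end{theo}

Item (1) is in \S\S 5--6 of \cite{P13} (see also \S 1.1 there), item (2) is in \S 6 of \cite{P07}, and item (3) is in \S 4 of \cite{P10a}. The next statement is a variant of theorem 5.2 of \cite{P15}.

\begin{prop}\label{omega}
There is an object $\Omega$ of $\BB$, with a commuting action of a power series ring $R$ in two variables over $\Fp$, such that:
\begin{enumerate}
\item as a representation of $K$, $\Omega$ is an injective envelope of $\sigma \oplus \ts$;
\item the subrepresentations of $\Omega$ are the $\Omega[\mathfrak{a}]$, for $\mathfrak{a}$ an ideal of $R$, and those of finite length are given by the open ideals;
\item every nonzero $a \in R$ acts surjectively on $\Omega$.
\end{enumerate}
If $\mm$ is the maximal ideal of $R$, then $\Omega[\mm]=\pi$, and $C[\mm]$ is the socle of $C$ for every subquotient $C$ of $\Omega$.
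\end{prop}

\begin{proof}
Let $\sigma'$ be an irreducible representation of $K$. The socle of the discrete $\tR$-module $\Hom_K(\sigma',\tO)$ is $\Hom_K(\sigma',\pi)$. This module is therefore zero unless $\sigma' \in \{\sigma,\ts\}$, and in these two cases its dual is a quotient ring of $\tR$. The operator $T$ on $\Hom_K(\sigma',\tO) = \Hom_G(\ind_K^G \sigma',\tO)$ is $\tR$-linear. It is surjective, because $T$ is injective on $\ind_K^G \sigma'$ and $\tO$ is an injective object, and its kernel is the line $\Hom_G(\pi,\tO)$. The two quotient rings are thus isomorphic to $\Fp[\![T]\!]$.

A vector space is not the union of two hyperplanes, so some $r \in \tR$ maps to a uniformizer in both rings. Let $R=\tR/r$ and $\Omega = \tO[r]$. Compact induction is exact, so $\tO$ is injective over $K$. The exact sequence $0 \to \Omega \to \tO \xrightarrow{r} \tO \to 0$ then shows that $\Ext^1_K(\sigma',\Omega)=0$ for all $\sigma'$, and that the $K$-socle of $\Omega$ is $\sigma \oplus \ts$. This proves (1). The rest follows from the anti-equivalence, under which $\Omega$ corresponds to $R$.
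\end{proof}

We also need a fact about Iwasawa algebras.

\begin{prop}\label{faith}
An infinite $I_1$-module is faithful over $\Fp[\![I_1]\!]$, and an infinite $N$-module is faithful over $\Fp[\![N]\!]$.
\end{prop}

\begin{proof}
The group $I_1$ is isomorphic to an open torsion-free subgroup of $\SL_2(\Zp)$. By theorem C of \cite{AWZ}, the only prime ideals of the noetherian local domain $\Fp[\![I_1]\!]$ are $0$ and the maximal ideal. Every nonzero two-sided ideal is therefore open, and a module killed by an open ideal is finite. The group $N$ has no nontrivial finite normal subgroup, so $\Fp[\![N]\!]$ is a prime ring by theorem A of \cite{AB}. A nonzero two-sided ideal then contains a regular element. The quotient by this ideal is torsion over $\Fp[\![I_1]\!]$, so the ideal meets $\Fp[\![I_1]\!]$ nontrivially.
\end{proof}

\section{Positive subspaces}
\label{pos}

If $V$ is an $I$-module, let $\Phi(V)$ be the $I$-submodule $\oplus_{x \in \Fp} k_x \otimes V$ of $\ind_I^K V$. Let $\QQ$ be the quotient of the category of $I$-modules by the subcategory of finite modules, and let $\lambda(V) \leq \infty$ be the length of $V$ in $\QQ$. Semilinear bijections preserve $\lambda$. The functor $\Phi$ is exact and takes infinite modules to infinite modules, so that
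\begin{equation}\label{lam}
\lambda(\Phi(V)) \geq \lambda(V).
\end{equation}

\begin{lemm}\label{count}
If $C \in \BB$ has finite length and $V$ is a finite $I$-module, then $\lambda(C \otimes V)$ is finite, and $C \otimes V$ has only finitely many minimal infinite $I$-submodules.
\end{lemm}

\begin{proof}
The $I$-modules $X$ that have finitely many $u$-fixed vectors are those whose dual $X^\vee$ is finitely generated over $\Fp[\![u-1]\!]$, and they are stable under subquotients. For such an $X$, let $D(X) = X^\vee[1/(u-1)]$. This is a finite-dimensional vector space over $\Fp(\!(u-1)\!)$, on which $\Gamma = \smat{\Zp^\times&0\\0&1}$ acts compatibly with its action on that field. The functor $D$ is exact, and $D(X)=0$ if and only if $X$ is finite. Hence $\lambda(X)$ is finite and $\End_{\QQ}(X)$ embeds in $\End_\Gamma(D(X))$. The latter is finite, since $\Fp(\!(u-1)\!)^\Gamma = \Fp$.

The module $V$ has a filtration by characters. By (3) of theorem \ref{pas}, $C \otimes V$ therefore has finite length in $\QQ$, and its simple subquotients have finite endomorphism rings. It follows that it has finitely many simple subobjects in $\QQ$. A minimal infinite submodule defines a simple subobject, and two distinct ones have finite intersection, so they define distinct subobjects.
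\end{proof}

Let $C$ be a subquotient of $\Omega$. If $A \subset C$ is $I$-stable and $\eta \in \Fp \cup \{\infty\}$, we write $A_\eta = k_\eta A$. A subspace $B \subset C$ is \emph{positive} if it is stable under $I$ and $t$. In this section, we then write
\[ A = sB \quad\text{and}\quad Y = A \cap B, \]
so that $Y$ is an $N$-module. We have $A_x = u^x t B \subset B$ for $x \in \Fp$. Translating by $K$ gives $A_{\eta'} \subset B_\eta$ whenever $\eta' \neq \eta$.

\begin{lemm}\label{gen}
If $B$ is positive, then the subrepresentation generated by $B$ is the increasing union $\cup_{n \geq 0} t^{-n} B$. If $B \neq 0$, then $Y$ contains $\pi^{I_1}$ for some copy of $\pi$ in $C$.
\end{lemm}

\begin{proof}
The union is stable under $P$, hence under $G$ by theorem \ref{pas}. If it is nonzero, it contains a copy of $\pi$, and $B \cap \pi \neq 0$. The $I$-module $B \cap \pi$ then contains one of the lines $\sigma^{I_1}$ and $\ts^{I_1}$. If it contains the first one, then $A$ contains the second one, and $B$ contains $\sum_{x \in \Fp} k_x \ts^{I_1} = \ts$. The other case is symmetric. Hence $B$ contains $\pi^{I_1}$, which is stable under $s$.
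\end{proof}

\begin{lemm}\label{yfin}
If $C$ has finite length, and $B \subset C$ is positive and contains no nonzero subrepresentation, then $Y$ is finite.
\end{lemm}

\begin{proof}
Let $Y^+ = \sum_\eta Y_\eta$, a $K$-submodule of $C$ contained in $B$. If $\sum_\eta a_\eta = 0$ with $a_\eta \in A_\eta$, then $a_\eta \in A_\eta \cap B_\eta = Y_\eta$ for all $\eta$. The natural map $\Phi(A/Y) \to B/Y^+$ is therefore injective, and \eqref{lam} gives
\[ \lambda(B/Y) = \lambda(A/Y) \leq \lambda(B/Y^+). \]
These lengths are finite by lemma \ref{count}, so $Y^+/Y$ is finite.

Let $Y^0$ be the smallest $I$-submodule of finite index in $Y$. It is stable under $N$. It is also the smallest subspace of finite index in $Y^+$ that is stable under some open subgroup, so it is stable under $K$. Hence it is a subrepresentation contained in $B$, and $Y^0=0$.
\end{proof}

\begin{prop}\label{fl}
If $C$ is a subquotient of $\Omega$, generated by a positive subspace $B$ that contains no nonzero subrepresentation, then $C$ has finite length.
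\end{prop}

\begin{proof}
The subspace $\{ b \mid Rb \subset B\}$ is positive. If $v \in C$, then $Rv$ is finite, so $t^n Rv \subset B$ for $n \gg 0$ by lemma \ref{gen}. This subspace thus generates $C$, and we may assume that $B$ is stable under $R$.

The socle $C[\mm]$ has finite length, since $C$ is admissible. Lemma \ref{yfin} applied to $B \cap C[\mm]$ shows that $Y[\mm]$ is finite, so that $Y^\vee$ is a finitely generated $R$-module. The ring $\End_R(Y^\vee)$ then satisfies a polynomial identity. The ring $\Fp[I_1]$ satisfies none, because $I_1$ contains a nonabelian free group. Hence $\Fp[\![I_1]\!]$ does not act faithfully on $Y$, and $Y$ is finite by proposition \ref{faith}.

The subrepresentation $C_1$ generated by $Y$ therefore has finite length. The edges of the tree of $G$ are indexed by $G/N$, and sorting them by their position relative to the base edge gives $G = \cup_{n \geq 0} (I t^n N \cup s I t^n N)$. Every translate of $Y$ thus lies in $B$ or in $A$, so that $C_1 = (C_1 \cap A) + (C_1 \cap B)$. Suppose that $a \in A$ and $b \in B$ are congruent modulo $C_1$, and write $a-b=a'-b'$ with $a' \in C_1 \cap A$ and $b' \in C_1 \cap B$. We have $a-a' = b-b' \in Y$, so $a \in C_1$. The images of $A$ and $B$ in $C/C_1$ therefore intersect in $0$. By lemma \ref{gen}, the image of $B$ is zero, and $C=C_1$.
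\end{proof}

\section{The representations}
\label{cons}

Let $U = \ind_I^K \alpha^{-1}$, and let $\ell : U \to \alpha^{-1}$ be the evaluation at $1$. There is a nonsplit exact sequence $0 \to \sigma \to U \to \ts \to 0$. Let $e$, $h$, $f$ be the monomial basis of $\sigma$, with $e \in \sigma^{I_1}$, scaled so that $\ell(f)=1$. We have $\ell(e)=\ell(h)=0$ and
\begin{equation}\label{kx}
k_x e = -(x^2 e + 2x h + f) \quad \text{for $x \in \Fp$.}
\end{equation}

The representation $\sigma$ is the adjoint representation, and $\sigma$ and $\ts$ are self-dual. The action of the Lie algebra on $\ts$ thus gives $K$-embeddings $\sigma \to \ts \otimes \ts$ and $\ts \to \sigma \otimes \ts$. Hence $\sigma \oplus \ts$ embeds in the injective $K$-module $\Omega \otimes \ts$, and so does its injective envelope $\Omega$. Fix such an embedding, and let $E \subset \Omega \otimes U$ be the inverse image of this copy of $\Omega$. It is an injective $K$-module, with an exact sequence
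\[ 0 \to \Omega \otimes \sigma \to E \to \Omega \to 0. \]
We also write $\ell$ for the map $1 \otimes \ell : E \to \Omega$. Let
\[ E^1 = \Omega \otimes e, \qquad E^0 = \ker(\ell : E \to \Omega), \qquad M = E^0/E^1, \qquad H = \Omega \otimes h \subset M. \]
The $I$-modules $H$ and $M/H = E/(\Omega \otimes \sigma)$ are both isomorphic to $\Omega$. Note that $M$ is contained in $\Omega \otimes U^0$, where $U^0 = \ker(\ell : U \to \Fp)/\Fp e$, and that $R$ acts on $\Omega \otimes U^0$.

Let $\TT$ be the set of semilinear involutions $\tau$ of $M$ such that $H \cap \tau H = 0$. It is not empty, since $M \simeq H \oplus \Omega$ has the involution $(v,v') \mapsto (sv',sv)$. If $\tau \in \TT$, then $M = H \oplus \tau H$, because both sides are injective $I$-modules with socles of the same dimension.

From now on, $L$ has residue field $\Fp$.

\begin{defi}\label{lift}
Let $\tau \in \TT$. A \emph{lift} of $\tau$ is an $L$-Banach representation $\Pi$ of $G$, together with a $K$-stable open bounded lattice $\Theta$, a $K$-isomorphism $\Theta/\varpi\Theta = E$, and an $I$-stable decomposition $\Theta = \Theta^+ \oplus \Theta^0 \oplus \Theta^-$, such that:
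\begin{enumerate}
\item $\Theta^+$ reduces to $E^1$ and $\Theta^+ \oplus \Theta^0$ reduces to $E^0$;
\item $\varpi s \Theta^- = \Theta^+$ and $s\Theta^0 = \Theta^0$;
\item $\varpi s$ induces the map $v \mapsto s\ell(v) \otimes e$ on $E$, and $s$ induces $\tau$ on $\Theta^0/\varpi\Theta^0 = M$.
\end{enumerate}
\end{defi}

\begin{prop}\label{exist}
Every $\tau \in \TT$ has a lift. The restriction of a lift to $K$ is a direct summand of some $C^0(K,L)^n$, and $t$ has norm at most $|\varpi|^{-1}$ for the norm defined by $\Theta$.
\end{prop}

\begin{proof}
The dual of an injective module over a compact open subgroup $\Gamma$ is a finitely generated projective $\Fp[\![\Gamma]\!]$-module. It lifts to a projective $\OO[\![\Gamma]\!]$-module, uniquely up to isomorphism, and maps between such modules lift as well. By duality, injective $\Gamma$-modules lift to direct summands of some $C^0(\Gamma,\OO)^n$, and every $\varpi$-adically complete torsion-free lift is of this form.

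Let $\Theta$ be the lift of the $K$-module $E$. The $I$-modules $E^1$, $M$ and $E/E^0$ are injective, so the filtration of $E$ splits, and the splitting lifts to a decomposition of $\Theta$ satisfying (1). The involution $\tau$ makes $M$ into an $N$-module, which is injective as $[N:I]=2$. Lifting this module gives a semilinear involution $s$ of $\Theta^0$. The map $v \mapsto s\ell(v) \otimes e$ is a semilinear bijection $E/E^0 \to E^1$, and we lift it to a semilinear bijection $\psi : \Theta^- \to \Theta^+$. Let $s$ act by $\varpi^{-1}\psi$ on $\Theta^-$, and by $\varpi\psi^{-1}$ on $\Theta^+$. This defines a bounded semilinear involution of $\Pi = \Theta[1/\varpi]$, hence a continuous action of $G = K *_I N$. Finally, $\varpi t = w \cdot \varpi s$ preserves $\Theta$.
\end{proof}

If $E'$ is a $K$-submodule of $E$, we attach to it the spaces
\[ B = \ell(E') \subset \Omega, \qquad A = sB, \qquad M' = (E' \cap E^0)/(E' \cap E^1) \subset M, \]
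and the subrepresentation $C \subset \Omega$ generated by $B$. We say that $E'$ is \emph{$\tau$-closed} if $A \otimes e \subset E'$, if $\tau M' = M'$, and if the $I$-module
\[ M'' = (E' \cap E^0)/(A \otimes e) \]
admits a semilinear bijection to itself.

\begin{lemm}\label{red}
If $\Pi$ is a lift of $\tau$, and $\Pi'$ is a closed subrepresentation of $\Pi$, then the image $E'$ of $\Theta' = \Theta \cap \Pi'$ in $E$ is $\tau$-closed.
\end{lemm}

\begin{proof}
We have $E' = \Theta'/\varpi\Theta'$. The image of $\varpi s\Theta' \subset \Theta'$ in $E'$ is $A \otimes e$. As $s\Theta = \varpi^{-1}\Theta^+ \oplus \Theta^0 \oplus \varpi\Theta^-$, the inverse images of $E^0$ and $E^1$ in $\Theta$ are $\Theta \cap s\Theta$ and $\varpi\Theta + \varpi s\Theta$. The inverse image of $E' \cap E^0$ in $\Theta'$ is therefore $\Theta' \cap s\Theta'$, and
\[ M'' = \frac{\Theta' \cap s\Theta'}{\varpi\Theta' + \varpi s\Theta'}, \qquad M = \frac{\Theta \cap s\Theta}{\varpi\Theta + \varpi s\Theta}. \]
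The element $s$ acts on both quotients, compatibly with the natural map $M'' \to M$. The image of this map is $M'$, and $s$ acts on $M$ by $\tau$.
\end{proof}

\begin{lemm}\label{hull}
If $E'$ is $\tau$-closed, then $B$ is positive, $E' \subset C \otimes U$ and $M' \subset C \otimes U^0$.
\end{lemm}

\begin{proof}
The space $B$ is $I$-stable, and it contains $\ell(w(A \otimes e)) = tB$. If $v \in E'$ and $k \in K$, then $(1 \otimes (\ell \circ k))(v) = k^{-1}\ell(kv)$ belongs to $C$. The linear forms $\ell \circ k$ span the dual of $U$, so $v \in C \otimes U$.
\end{proof}

\section{Generic involutions}
\label{geninv}

Let $\XX$ be the set of minimal infinite $I$-submodules of $M$ that are contained in $C \otimes U^0$ for some subrepresentation $C \subset \Omega$ of finite length. The ring $R$ has countably many open ideals, so $\XX$ is countable by lemma \ref{count}. We say that $\tau \in \TT$ is \emph{generic} if for every $X \in \XX$, no nonzero element of $R$ kills $\tau X$. This section is devoted to the following result.

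\begin{prop}\label{baire}
Generic involutions exist.
\end{prop}

\begin{lemm}\label{tors}
Let $Q$ be a closed subgroup of a profinite $R$-module. If every element of $Q$ is killed by a nonzero element of $R$, then some nonzero element of $R$ kills $Q$.
\end{lemm}

\begin{proof}
Let $Q_n$ be the set of $q \in Q$ that are killed by an element of the compact set $R \setminus \mm^n$. It is closed, and $Q_n \pm Q_{n'} \subset Q_{n+n'}$. By Baire's theorem, some $Q_n$ contains an open subgroup. This subgroup has finite index, so $Q=Q_n$ for some larger $n$.

Since $R$ is factorial, each $q \in Q$ has a nonzero localization at fewer than $n$ primes of height one. Suppose that there are $2n$ primes $\pp$ of height one such that $Q$ has an element with nonzero localization at $\pp$, and choose a finite subgroup $Q'$ containing one such element for each of them. For each $\pp$, at least half of the elements of $Q'$ are nonzero at $\pp$. Some element of $Q'$ is then nonzero at $n$ primes or more, which is absurd.

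There are thus only finitely many such primes. Let $b$ be the $n$-th power of the product of their generators. For every $q \in Q$, the element $bq$ vanishes at all primes of height at most one, so it is killed by a power of $\mm$. By Baire's theorem again, one of the closed subgroups $\{ q \mid \mm^j bq = 0\}$ is open. It has finite index, so that $\mm^j bQ=0$ for some larger $j$.
\end{proof}

\begin{proof}[Proof of proposition \ref{baire}]
The topology of pointwise convergence makes $\TT$ a compact metrizable space: semilinear maps preserve the finite spaces $M^\Gamma$, for $\Gamma \subset I_1$ open and normal in $N$, and the condition $H \cap \tau H=0$ can be checked on $M^{I_1}$. Fix $X \in \XX$. For every $n$, the set of $\tau$ such that $\tau X$ is killed by an element of $R \setminus \mm^n$ is closed. By Baire's theorem, it is enough to show that the set of $\tau$ such that $\tau X$ has zero annihilator in $R$ is dense.

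Take $\tau \in \TT$ and $\Gamma$ as above. Let $s$ act by $\tau$, so that $M = \ind_I^N H$ is an injective $N$-module. As $H \simeq \Omega$ is decomposable, we can write $M = M_1 \oplus M_2$ with $M_1$ and $M_2$ nonzero $N$-modules, numbered so that the projection of $X$ to $M_1$ is infinite. Let $Q$ be the compact group of semilinear maps $\theta : M \to M_2$ that vanish on $M_2 + M^\Gamma$ and satisfy $\theta\tau = -\tau\theta$. If $\theta \in Q$, then $\theta^2=0$, so $\tau+\theta$ belongs to $\TT$, and it agrees with $\tau$ on $M^\Gamma$.

Let $\Sigma = \sum_{\theta \in Q} \theta X$. We claim that $\Sigma + \tau\Sigma = M_2$. The maps $\tau\theta$ are exactly the $N$-linear maps $M/(M_2+M^\Gamma) \to M_2 \otimes \varepsilon$, where $\varepsilon$ is the nontrivial character of $N/I$. The image $X'$ of $X + \tau X$ in $M/(M_2+M^\Gamma)$ is an infinite $N$-module, so it is faithful by proposition \ref{faith}. Let $v \in M_2 \otimes \varepsilon$. Its annihilator in $\Fp[\![N]\!]$ is open, so by compactness it contains the annihilator of some $(v_1,\hdots,v_j) \in (X')^j$. Since $M_2 \otimes \varepsilon$ is injective, there are $\theta_1,\hdots,\theta_j \in Q$ such that $v = \sum_i \tau\theta_i(v_i)$. As $\tau\theta(X+\tau X) = \theta X + \tau\theta X$, this proves the claim.

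If $a \in R$ is nonzero, then it acts surjectively on the $I$-module $\Omega \otimes U^0$, so the dual of its kernel has rank $0$ over $\Fp[\![I_1]\!]$. If $a$ killed $\Sigma$, then the duals of $\Sigma$, $\tau\Sigma$ and $M_2$ would have rank $0$. But $M_2$ is injective and nonzero, so no such $a$ exists. We now apply lemma \ref{tors} to the image of $Q$ in the profinite $R$-module of semilinear maps $X \to \Omega \otimes U^0$. It gives $\theta \in Q$ such that $\theta X$ has zero annihilator. Since $R$ is a domain, at least one of $\tau X$ and $(\tau+\theta)X$ has zero annihilator.
\end{proof}

\section{Nilpotence orders}
\label{nil}

If $V$ is a finite $I$-module, let $o(V)$ and $\bo(V)$ be the nilpotence orders of $u-1$ and $\bu-1$ on $V$. These numbers do not increase when passing to a subquotient, are subadditive in exact sequences, and do not change when $V$ is twisted by a character. A semilinear bijection exchanges $o$ and $\bo$. Since $\bu = wu^pw$ and $u^p-1=(u-1)^p$, we have
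\begin{equation}\label{ordphi}
o(\Phi(V)) = p \cdot \bo(V),
\end{equation}
and if $V$ is a $K$-module, then $\bo(V) = \lceil o(V)/p \rceil$, so that
\begin{equation}\label{ordk}
o(V) \geq p(\bo(V)-1)+1.
\end{equation}

Let $A$ be an $I$-submodule of $\Omega$. We view the elements of $\Phi(A)$ as families $a=(a_x)_{x \in \Fp}$ with $a_x \in A_x$, and we set
\[ \mu_j(a) = \sum_{x \in \Fp} x^j a_x \in \Omega, \qquad Z(A) = \ker \mu_0, \qquad S(A) = \mu_1(Z(A)). \]
By \eqref{kx}, the $K$-module generated by $A \otimes e$ in $E$ is the sum of $A \otimes e$ and of the set of vectors
\begin{equation}\label{span}
\mu_2(a) \otimes e + 2\mu_1(a) \otimes h + \mu_0(a) \otimes f, \qquad a \in \Phi(A).
\end{equation}
The map from $\Phi(A)$ to $E$ given by this formula is $I$-linear up to a twist by a character. In particular, if a $K$-submodule $E'$ contains $A \otimes e$, then $\mu_0(\Phi(A)) \subset \ell(E')$, and $S(A) \otimes h$ is an $I$-submodule of $M'$.

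\begin{lemm}\label{mom}
If $S(A)$ is finite, then so is $Z(A)$, and $o(Z(A)) \leq (p-1) \cdot o(S(A))$.
\end{lemm}

\begin{proof}
Let $Z_j$ be the common kernel of $\mu_0,\hdots,\mu_{j-1}$, so that $Z_1 = Z(A)$ and $Z_p = 0$. We have $(ua)_{x+1} = u a_x$, so $Z_j$ is stable under $u$, and $\mu_j : Z_j/Z_{j+1} \to \Omega$ is injective and commutes with $u$. If $j \geq 1$ and $a \in Z_j$, then $a' = (x^{j-1}a_x)_x$ belongs to $Z(A)$ and $\mu_j(a) = \mu_1(a')$. Each of the $p-1$ quotients $Z_j/Z_{j+1}$ thus embeds in $S(A)$.
\end{proof}

\begin{prop}\label{inf}
Let $\tau \in \TT$, and let $E' \neq 0$ be $\tau$-closed. If $C$ has finite length and $B$ contains no nonzero subrepresentation, then $M'$ is infinite.
\end{prop}

\begin{proof}
Suppose that $M'$ is finite. By lemma \ref{hull}, $B$ is positive and nonzero.

\emph{Step 1: some finite modules.} Write $E' \cap E^1 = A^+ \otimes e$, so that $A \subset A^+ \subset C$. The module $S(A^+)$ embeds in $M'$, so $Z(A^+)$ and $Z(A)$ are finite by lemma \ref{mom}. By \eqref{lam}, we have
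\[ \lambda(A) \leq \lambda(\Phi(A)) \quad\text{and}\quad \lambda(A^+) \leq \lambda(\Phi(A^+)) \leq \lambda(B) = \lambda(A) < \infty. \]
Hence $A^+/A$ and $B/\mu_0(\Phi(A))$ are finite. In particular, $M''$ is finite.

Let $B^{(0)}=B$ and $B^{(n+1)} = \mu_0(\Phi(sB^{(n)})) = \sum_x u^x t B^{(n)}$. These spaces form a decreasing sequence of nonzero positive subspaces, of finite index in $B$. The sequence is eventually constant, equal to some $B^\natural$. Let $A^\natural = sB^\natural$, so that $B^\natural = \mu_0(\Phi(A^\natural))$, and let
\[ J = B/B^\natural \qquad\text{and}\qquad m = o(S(A)). \]

\emph{Step 2: two bounds in terms of $m$.} The sequence $Z(A) \to \Phi(A/A^\natural) \to J$ is exact, because $\mu_0$ maps $\Phi(A^\natural)$ onto $B^\natural$. We have $\bo(A/A^\natural) = o(J)$, so \eqref{ordphi} and lemma \ref{mom} give $p \cdot o(J) \leq (p-1)m + o(J)$. Hence
\begin{equation}\label{oj}
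o(J) \leq m.
\end{equation}
Let $\Delta$ be the kernel of the $K$-linear map $\ind_I^K A^\natural \to \Omega$. The component at $\infty$ gives an exact sequence of $I$-modules
\[ 0 \to Z(A^\natural) \to \Delta \to Y^\natural \to 0, \quad\text{where}\quad Y^\natural = A^\natural \cap B^\natural. \]
The $N$-module $Y^\natural$ is finite by lemma \ref{yfin}, and $o(Y^\natural) = \bo(Y^\natural) \leq \bo(\Delta)$. By \eqref{ordk} and lemma \ref{mom}, we get $p(\bo(\Delta)-1)+1 \leq o(\Delta) \leq (p-1)m + \bo(\Delta)$. Hence
\begin{equation}\label{oz}
\bo(Z(A^\natural)) \leq \bo(\Delta) \leq m+1.
\end{equation}

\emph{Step 3: a finite $K$-module.} Let $E^\natural$ be the $K$-module generated by $A^\natural \otimes e$, and let $V = E'/E^\natural$. By \eqref{span}, $\ell(E^\natural) = B^\natural$, and $E^\natural \cap E^0$ is the sum of $A^\natural \otimes e$ and of the image of $Z(A^\natural)$. The images of $A \otimes e$ and of $E' \cap E^0$ define a filtration of $V$. Up to twists, its three graded pieces are a quotient of $A/A^\natural$, the quotient of $M''$ by the image of $Z(A^\natural)$, and $J$. In particular, $V$ is finite. Let $z = \bo(V)$.

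The third piece gives $o(A/A^\natural) = \bo(J) \leq z$. The second one, together with \eqref{oz} and the semilinear bijection of $M''$, gives
\begin{equation}\label{om}
o(M'') = \bo(M'') \leq z+m+1.
\end{equation}
Adding up the three pieces and using \eqref{oj}, we find that $o(V) \leq 2z+2m+1$. By \eqref{ordk},
\begin{equation}\label{first}
(p-2)z \leq 2m+p.
\end{equation}

\emph{Step 4: the role of $\tau$.} Let $W$ be the image of $E'$ in $E/(\Omega \otimes \sigma) = M/H$. It is a $K$-module quotient of $V$. It contains the image of $M'$, and the quotient of $W$ by this image is a quotient of $J$, up to a twist. By \eqref{oj} and \eqref{om}, we have $o(W) \leq z+2m+1$.

The module $\tau(S(A) \otimes h)$ is contained in $M' \cap \tau H$, so it embeds in $W$. Hence $m \leq \bo(W) \leq z$, and $o(W) \geq p(m-1)+1$ by \eqref{ordk}.

By lemma \ref{gen}, $A$ contains the vector $v \in \pi^{I_1}$ corresponding to $e$ under $\sigma \subset \pi$. If $a = (x^{p-4} k_x v)_x$, then \eqref{kx} shows that $\mu_0(a)=0$ and $\mu_1(a) = v$. Hence $v \in S(A)$ and $m \geq 1$. Moreover, $\tau(v \otimes h)$ gives a nonzero vector of $W$ on which $I$ acts by $\alpha^{-1}$. It generates a nonzero quotient of $U$, so $\ts$ is a subquotient of $W$, and $o(W) \geq p-2$. We have shown that
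\begin{equation}\label{second}
1 \leq m \leq z \qquad\text{and}\qquad \max\{ p-2,\ p(m-1)+1 \} \leq z+2m+1.
\end{equation}

\emph{Step 5: the contradiction.} By \eqref{first} and \eqref{second}, $(p-4)z \leq p$. As $p \geq 7$, this implies that $m \leq z \leq 2$. If $m=2$, then \eqref{second} gives $p+1 \leq 7$. If $m=1$, then \eqref{first} gives $z=1$, and \eqref{second} gives $p-2 \leq 4$. Both are impossible.
\end{proof}

\section{Proof of the theorems}
\label{pta}

\begin{theo}\label{main}
If $\tau \in \TT$ is generic, then every lift of $\tau$ is absolutely irreducible.
\end{theo}

\begin{proof}
Let $\Pi$ be a lift of $\tau$, and let $\Pi' \neq 0$ be a closed subrepresentation. By lemma \ref{red}, its reduction $E'$ is nonzero and $\tau$-closed.

Suppose that $C \neq \Omega$. Then $C$ is killed by a nonzero element of $R$, and so is $M'$ by lemma \ref{hull}. As $\tau M'=M'$ and $\tau$ is generic, $M'$ contains no element of $\XX$. If $B$ contained a nonzero subrepresentation, then $B$ and $A$ would contain $\pi$, so $E'$ would contain $\pi \otimes \sigma$, and $M'$ would contain $\pi \otimes h$, which contains an element of $\XX$. Hence $B$ contains no nonzero subrepresentation. Proposition \ref{fl} now shows that $C$ has finite length, and proposition \ref{inf} shows that $M'$ is infinite. A minimal infinite submodule of $M' \subset C \otimes U^0$ belongs to $\XX$, which is a contradiction.

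We therefore have $C=\Omega$. Let $C'$ be the largest subrepresentation contained in $B$. By proposition \ref{fl}, $\Omega/C'$ has finite length. It is thus killed by a nonzero element of $R$, and since this element acts surjectively on $\Omega$, we have $C'=\Omega$. Hence $A=B=\Omega$ and $E' \supset \Omega \otimes \sigma$. The space $M'$ then contains $H + \tau H = M$, so that $E'=E$ and $\Pi'=\Pi$.

This proves that $\Pi$ is irreducible. The $K$-module $E$ is injective and isomorphic to $(\Omega \otimes \sigma) \oplus \Omega$, so
\[ \dim_L \Pi^K = \dim E^K = \dim \Hom_K(\sigma,\Omega) + \dim \Omega^K = 1. \]
The division algebra $\End_G(\Pi)$ acts on this line, so it is equal to $L$. By theorem 1.1 of \cite{DS}, $\Pi$ is absolutely irreducible.
\end{proof}

Theorem A follows from propositions \ref{exist} and \ref{baire} and theorem \ref{main}.

We turn to theorem B. Fix a lift $\Pi$ of a generic involution $\tau$. If $k = j(p+1)$ with $j$ even, then the $j$-th power of the Dickson invariant, which has degree $p+1$, is a $K$-fixed vector in the reduction of $V_k$. Since $E$ is injective and $E^K \neq 0$, we have $\Hom_K(V_k,\Pi) \neq 0$. The Casimir operator acts on $V_k$ by $k(k+2)$, up to normalization, so it has infinitely many eigenvalues on the locally analytic vectors of $\Pi$. This justifies what was said about them in the introduction.

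The element $s$ acts on the finite-dimensional space $D_k = \Hom_I(V_k,\Pi) = (V_k^* \otimes \Pi)^I$, and so does the projector $e_K = (p+1)^{-1} \sum_\eta k_\eta$ onto $\Hom_K(V_k,\Pi)$. The Hecke operator is the restriction of $(p+1)e_K s$ to this subspace, so that
\[ c_k(\Pi) = (p+1) \Tr(e_K s \mid D_k). \]
The operators $s$ and $e_K$ do not commute on $D_k$. Otherwise, $(V_k^* \otimes \Pi)^K$ would be stable under $G$, and $\Pi$ would have a nonzero finite-dimensional subrepresentation.

For $\delta \in \varpi\End_I(\Theta)$, let $\Pi_\delta$ be the representation of $G$ on the space of $\Pi$, in which $K$ acts as before and $s$ acts by $(1+\delta)s(1+\delta)^{-1}$. Transporting the decomposition of $\Theta$ by $1+\delta$ shows that $\Pi_\delta$ is again a lift of $\tau$. It therefore has all the properties listed in theorem A. If $\delta_k$ is the endomorphism of $D_k$ induced by $\delta$, then
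\[ c_k(\Pi_\delta) = (p+1) \Tr\bigl(e_K (1+\delta_k) s (1+\delta_k)^{-1}\bigr). \]
This is an analytic function of $\delta_k$. Its differential at $0$ is $\delta_k \mapsto (p+1)\Tr(\delta_k(se_K - e_Ks))$, which is not zero.

The $V_{k_i}$ are absolutely irreducible and pairwise non-isomorphic representations of $I$, so $\oplus_i V_{k_i} \otimes D_{k_i}$ is an $I$-subrepresentation of $\Pi$. Its endomorphisms extend to $\Pi$, which is injective among the admissible Banach representations of $I$. The image of $\varpi\End_I(\Theta)$ in $\prod_i \End_L(D_{k_i})$ is thus an open lattice. By the implicit function theorem, the points $(c_{k_1}(\Pi_\delta),\hdots,c_{k_d}(\Pi_\delta))$ cover a nonempty open subset of $L^d$. This proves theorem B.

\end{document}
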